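# Conformal invariance of critical percolation is stable under small perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently small quasi-local perturbation of critical site percolation on the triangular lattice, invariant under translations and rotation by $2\pi/3$, has a density at which its scaling limit is that of the unperturbed model. In particular it satisfies Cardy's formula. The perturbed model need not be independent, monotone, self-dual or planar. Examples include site–bond percolation with bond density near one, percolation with rare crossing bonds, and Ising spin clusters at sufficiently high temperature.

## 1. Introduction

Schramm and Smirnov [SS] constructed scaling limits of planar percolation and showed that they can be glued along curves. They explain, after their Question 1.7, what gluing should ultimately serve: universality, and the renormalization theory envisaged by Langlands [La]. The basic prediction of that theory is that the scaling limit is a fixed point with one unstable direction. A small isotropic change in the microscopic rules should only move the critical point. We prove this prediction.

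### 1.1 The theorem

Let $\mathbb T=\mathbb Z+e^{i\pi/3}\mathbb Z$, with sites drawn as hexagons. Write $B_r(x)$ for the graph ball, $B_r=B_r(0)$, and $\partial B_r=B_r\setminus B_{r-1}$. Let $\mathcal R$ be the rotation by $2\pi/3$ about $0$.

Fix an integer $L\ge1$. An *element* is a site, or a bond joining two sites at distance at most $L$. A *configuration* declares each element open or closed. An *open path* is a walk using only open sites and open bonds. For $\omega\in\{0,1\}^{\mathbb T}$, the standard configuration $\Phi^0(\omega)$ gives site $x$ the state $\omega_x$ and opens exactly the bonds of length one. *Standard percolation* is $\Phi^0(\omega)$ with $\omega$ i.i.d. Bernoulli$(1/2)$.

Let $Y=(Y_x)_{x\in\mathbb T}$ be auxiliary i.i.d. variables. Symmetries may also act on their values, preserving their law.

**Definition.** A measurable map $\Phi(\omega,Y)$ into configurations is an *$(L,\varepsilon)$-perturbation* if there are maps $\Phi^\ell(\omega,Y)$, $\ell\ge1$, such that:

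1. $\Phi$ and all $\Phi^\ell$ commute with translations and with $\mathcal R$.
2. The state $\Phi^\ell_e$ of an element $e$ depends only on $(\omega,Y)$ within distance $\ell$ of $e$.
3. For every $\omega$, $e$ and $\ell\ge0$, we have $\mathbb P_Y(\Phi_e\ne\Phi_e^\ell)\le\varepsilon \exp(-\ell/L)$.

It is a *site model* if all these maps leave the bonds standard. Let $G_p=\Phi(\omega,Y)$, where $\omega$ is i.i.d. Bernoulli$(p)$ and independent of $Y$.

**Theorem 1.** *There is an absolute constant $a>0$, and for each $L$ there are $\varepsilon_0,C>0$, such that every $(L,\varepsilon)$-perturbation with $\varepsilon\le\varepsilon_0$ has a density $p_*$, with $|p_*-\frac12|\le C\varepsilon$, for which the following holds.*

*For every $n$, one can couple $G_{p_*}$ with standard percolation so that, with probability at least $1-Cn^{-a}$:*

- *Every open path of either configuration that lies in $B_n$ and has diameter at least $Cn^{1-a}$ is within Fréchet distance $Cn^{1-a}$ of an open path of the other.*
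- *For a site model, the same holds for the loops separating open from closed hexagons, under a one-to-one matching.*

*If the maps defining a site model also commute with lattice reflections and with exchange of colours, then $p_*=\frac12$.*

Say that a topological quadrilateral $Q$ is crossed if some open path has a subarc in $Q$ joining its two distinguished sides. By the proof of [SS, Lemma 5.1], $Q$ lies between a slightly shorter and wider quadrilateral and a slightly longer and narrower one, whose standard crossing probabilities are arbitrarily close. In our coupling, the two models therefore agree on the crossing of $Q$ with probability tending to one as the mesh tends to zero. Together with [Sm1, CN1], this gives:

**Corollary.** *The joint crossing probabilities of $G_{p_*}$ converge to those of standard percolation. In particular, Cardy's formula holds in every Jordan quadrilateral. For site models, the interface loops converge to full-plane $\mathrm{CLE}_6$.*

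### 1.2 Examples

**Site–bond and nonplanar percolation.** Independently, open sites with probability $p$, close nearest-neighbour bonds with probability $t_1$, and open bonds of length $j\in\{2,\dots,L\}$ with probability $t_j$. This is an $(L,\max_j t_j)$-perturbation. Indeed, let $Y_x$ contain a uniform variable for each bond at $x$, and decide each bond from the sum modulo one of its two variables.

Here $p_*$ is the percolation threshold. The coupling excludes both an infinite cluster and exponential decay at $p_*$, while exponential decay holds below the threshold [Me, AB].

**The high-temperature Ising model.** Put $t=\tanh(6|\beta|)$, and run heat-bath dynamics on $\mathbb T$ during $(-\infty,0]$ with Poisson clocks. With probability $1-t$, an update uses a fair coin. Otherwise it chooses $+$ with probability $\frac12(1+t^{-1}\tanh(\beta S))$, where $S$ is the sum of the neighbouring spins.

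Let $\omega_x$ be the coin attached to the last update at $x$, and put all other randomness in $Y$. Define $\Phi^\ell$ by tracing updates backwards and using the coins at generation $\ell$. An error requires a chain of $\ell+1$ updates of the second kind, which has probability at most $6^\ell t^{\ell+1}$. For small $t$ we obtain a symmetric site model that is a $(1,t)$-perturbation, and $G_{1/2}$ is the Ising measure. Thus, *for small $|\beta|$, Ising spin clusters on $\mathbb T$ satisfy Cardy's formula and their boundaries converge to $\mathrm{CLE}_6$.*

### 1.3 Previous results

Smirnov [Sm1] proved conformal invariance of standard percolation, and Camia and Newman [CN1] obtained its loop limit. Smirnov's argument was extended to special correlated models that retain a colour-switching identity [CL, BCL]. The same limit is known for local dynamics and nonessential enhancements that leave macroscopic connections unchanged [CNS, Cm].

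Two 2026 preprints prove Cardy's formula for bond percolation on $\mathbb Z^2$ and for Voronoi percolation [O1, O2], both self-dual models. Star–triangle methods give universality within integrable families; see [DKKMO] and also [HM].

Smirnov [Sm2] conjectured that high-temperature Ising interfaces have the percolation limit. Feng [Fe] gave a heuristic strategy for all $\beta<\beta_c$ in November 2026 and announced a forthcoming proof. He reports that no conformal invariance result was known at any $\beta\in(0,\beta_c)$.

To my knowledge, Theorem 1 is the first proof of conformal invariance for percolation models with no duality, colour-switching or star–triangle relation, and with no explicit critical point. Its restrictions are that $\varepsilon$ is small and that the model has threefold symmetry. Without that symmetry one expects a linear image of the standard limit, which we do not prove.

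### 1.4 Method

We interpolate between models, following Kesten [Ke] and Beffara [Be]. A box of size $n$ contains about $n^2$ sites, each of influence about $n^{-5/4}$. Beffara observed that universality would follow from a cancellation reducing signed influences to $o(n^{-2})$, and he suggested the exponent $9/4$. Four-arm couplings such as those of [GPS] gain an unspecified small power, whereas a gain exceeding $3/4$ is needed.

Section 3 proves such a gain for standard percolation. Section 4 transfers it to perturbed models by a bootstrap over scales, which also locates $p_*$. There we change the model one cell at a time. The seams between cells are harmless because the four-arm exponent exceeds one, as in [SS, Theorem 1.5]. Section 5 constructs the coupling.

## 2. Facts about standard percolation

We write $\|\mu\|=\sup_{|F|\le1}\int F\,d\mu$. In Sections 2 and 3, the constants $c,C$ are absolute unless indicated otherwise.

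**(A) Arm exponents** [SW, No]. For $j=4,5,6$ and $\kappa>0$, the probability of $j$ disjoint monochromatic crossings of $B_R\setminus B_r$, not all of one colour, is at most $C_\kappa(r/R)^{(j^2-1)/12-\kappa}$. The probability that $0$ is pivotal for crossing $B_r$ between two opposite sides is $r^{-5/4+o(1)}$.

A *lattice quad* is a Jordan domain made of hexagons, with four marked boundary vertices. Its boundary arcs are alternately declared open and closed. It is crossed if an open path in it joins its two open arcs.

We encode a quad containing $0$ by a pair $(f,\theta)$. Here $f$ maps the unit disc $\mathbb D$ conformally onto it, with $f(0)=0$ and $f'(0)>0$. The marked points are $f(e^{i\theta_j})$, where
$$\theta\in\Theta=\{\theta_1<\theta_2<\theta_3<\theta_4<\theta_1+2\pi\}/\,2\pi\mathbb Z(1,1,1,1).$$
Let $\operatorname{gap}\theta$ be the smallest cyclic spacing. *Disc coordinates* are given by $f^{-1}$.

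Convergence of quads means convergence of $\theta$ and locally uniform convergence of $f$, with uniformly bounded domains. If the mesh tends to zero, then so do the diameters of the hexagons in disc coordinates, by Beurling's estimate.

**(B) Convergence to $\mathrm{SLE}_6$.** Along any convergent sequence of domains with mesh tending to zero, the exploration path in disc coordinates converges to chordal $\mathrm{SLE}_6$, together with its driving function [Sm1, CN2, BCL, KS]. See also [Ka] concerning rough boundaries.

We use this in radial form, via [LSW, Theorem 4.1]. Suppose $Q_m\to(f,\theta)$. Explore the interface from the $j$-th marked point, completing each excursion into a pocket that does not contain $0$. The unexplored component of $0$, marked by the tip and the other three points, is a lattice quad. Parametrize it by the decrease in log conformal radius. Up to any small positive cutoff for the gap, it converges in law to $(f\circ h_t,\theta_t)$, where $h_0(z)=z$ and
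$$d\theta_j=\sqrt6\,dB,\qquad d\theta_k=\cot\frac{\theta_k-\theta_j}{2}\,dt\ \ (k\ne j),\qquad \partial_th_t=-zh_t'\,\frac{e^{i\theta_j}+z}{e^{i\theta_j}-z}.\tag{2.1}$$
In particular $h_t'(0)=e^{-t}$. We denote the first collision time of the angles by $\zeta$.

**(C) Boundary arms.** Along a convergent sequence, consider in disc coordinates a half-annulus $\{z\in\mathbb D:y<|z-w|<s\}$, where $|w|=1$ and $s\le1/10$. In the limit, the probability of a monochromatic crossing is at most $C(y/s)^{1/4}$. The probability of three crossings of alternating colours is at most $C(y/s)^{3/2}$.

Indeed, these events are read from the exploration path started at a corner of the half-annulus. By (B), their limiting probabilities depend only on its modulus, and the half-plane exponents are $1/3$ and $2$ [SW].

## 3. The linear estimate

A *hole of radius $r$* is a colouring of $\partial B_r$ together with a partition of its open sites, in which adjacent open sites share a block. Put standard percolation outside $B_r$, and allow open paths to jump within blocks. The partition need not be planar.

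A *signed hole* is a signed measure $\mu$ of total mass zero on holes. For a lattice quad $Q\supset B_r$, define
$$u_\mu(Q)=\int\mathbb P(Q\text{ is crossed}\mid\xi)\,\mu(d\xi).$$
Filling $B_R\setminus B_r$ with standard percolation turns a hole of radius $r$ into one of radius $R$. Let $T_R\mu$ be the resulting signed hole. Finally, let $\Diamond_R$ be the rhombus $\{k+le^{i\pi/3}:|k|,|l|\le R\}$ with its corners marked.

**Proposition 2.** *There is $\eta\in(0,1/20]$ such that, for every signed hole $\mu$ of radius $r$:*

*(a) $\|T_R\mu\|\le C(r/R)^{6/5}\|\mu\|$ for all $R>r$.*

*(b) For each $K$ there is $r(K)$ such that, if $\mu$ is $\mathcal R$-invariant and $r(K)\le r<R\le R'\le Kr$, then*
$$\|T_R\mu\|\le C(R'/R)^{5/4}\,|u_\mu(\Diamond_{R'})|+C(r/R)^{2+\eta}\|\mu\|.$$
*The constant $C$ does not depend on $K$.*

Thus one crossing probability controls the whole effect of a symmetric signed hole, up to an error that is summable in two dimensions.

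### 3.1 A limiting martingale

Take $\mathcal R$-invariant signed holes $\mu_m$ of radii $r_m\to\infty$, with $\|\mu_m\|\le1$. Rescale the lattice by $1/r_m$ and write $u_m=u_{\mu_m}$. Let $\mathcal X$ be the set of pairs $(f,\theta)$ with $f$ bounded and univalent, $f(0)=0$, $f'(0)\ge100$ and $\theta\in\Theta$. By Koebe's theorem, the hole lies in $\{|z|<1/2\}$ in the disc coordinates of such an $f$.

**Lemma 3.** *There is $c_0\in(0,1]$ with the following properties. Suppose $Q_m\to(f,\theta)$, where $f'(0)\ge100$ and $\theta\in\overline\Theta$.*

*(i) $\limsup|u_m(Q_m)|\le C(\operatorname{gap}\theta)^{c_0}$.*

*(ii) Let $Q_m'\subset Q_m$ be lattice quads containing $0$. Suppose that, in the disc coordinates of $Q_m$, each arc of $Q'_m$ is within $4y$ of the corresponding arc of $Q_m$. Then $\limsup|u_m(Q_m)-u_m(Q'_m)|\le Cy^{c_0}$.*

*Proof.* The hole can affect the crossing only if it is joined to each of the four arcs by a path of that arc's colour. Since $\mu_m$ has mass zero, (C) around the shortest arc proves (i). The same argument for $Q_m'$ proves (ii) when $\operatorname{gap}\theta\le\kappa:=y^{1/20}$. So assume that $\operatorname{gap}\theta>\kappa$ and that $y$ is small. Put $s=y^{1/10}$ and fix a hole.

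Cover the $5y$-neighbourhood of each arc by $O(1/y)$ *boxes*. A box consists of the hexagons meeting a disc of radius $6y$ centred on the arc. Obtain $\omega^+$ from $\omega$ by opening the boxes of the open arcs, and obtain $\omega^-$ by closing the boxes of the closed arcs.

A crossing of $Q_m$ in $\omega^-$ avoids the closed arcs of $Q_m'$, so it contains a crossing of $Q_m'$ in $\omega$. A crossing of $Q_m'$ in $\omega$ extends to a crossing of $Q_m$ in $\omega^+$. It therefore suffices to bound the probability that passing from $\omega$ to $\omega^\pm$ changes the outcome for $Q_m$.

First modify the boxes centred within $2s$ of a marked point. A change of outcome requires an open crossing of a half-annulus of radii $3s$ and $\kappa/4$ about a marked point. This has limiting probability at most $C(s/\kappa)^{1/4}$.

Now modify the other boxes one at a time. Suppose the box centred at $w$ changes the outcome, and consider the configuration just before this change. Let $H$ be the half-annulus about $w$ of radii $20y$ and $s$. Previously modified hexagons in $H$ have the colour of the arc through $w$, and they are joined to it by modified paths of diameter at most $13y$. There are two cases.

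- If we are opening, some open crossing of $H$ is connected to the opposite open arc but not to the arc through $w$. It uses no modified hexagon, and it is flanked by two closed crossings of $H$.
- If we are closing, a crossing of $Q_m$ approaches and leaves the box through two open crossings of $H$. These are not connected within $H$, since otherwise the box could be bypassed. So a closed crossing lies between them. Between radii $40y$ and $s/2$ it uses no modified hexagon, since the open crossings separate it from the arc.

In either case $\omega$ has three alternating crossings between radii $40y$ and $s/2$. By (C), the sum of these probabilities is at most $Cy^{-1}(y/s)^{3/2}=Cy^{7/20}$ in the limit. ∎

Pass to a subsequence along which $u_m$ converges on fixed lattice approximations of every rational polygonal quad containing the hole. Such polygons can serve as $Q_m'$ in Lemma 3, with $y$ arbitrarily small. Hence there is a function $u$ on $\mathcal X$ such that
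$$u_m(Q_m)\to u(f,\theta)\quad\text{whenever}\quad Q_m\to(f,\theta).$$
The same polygon serves for all nearby quads, so $u$ is continuous. It is $\mathcal R$-invariant, and $|u|\le\min(1,C(\operatorname{gap}\theta)^{c_0})$.

Suppose that $g=f\circ\chi$ on $\{|z|\le1-y\}$, where $|\chi(z)-z|\le y/2$. Comparing both quads with $g((1-y)\mathbb D)$ gives
$$|u(f,\theta)-u(g,\theta)|\le Cy^{c_0}.\tag{3.1}$$

During the exploration in (B), the original quad is crossed if and only if the remaining quad is crossed. So $u_m$ is a martingale as long as the hole is untouched. Stop at a small gap, let $m\to\infty$, and remove the cutoff using Lemma 3(i). For each of the four processes (2.1), we obtain
$$u(f,\theta)=\mathbb E\big[u(f\circ h_t,\theta_t);\,t<\zeta\big]\qquad\text{if }e^{-t}f'(0)\ge100.\tag{3.2}$$

### 3.2 Finitely many Taylor coefficients suffice

**Lemma 4.** *There is an absolute integer $N$ such that, if $(f,\theta),(g,\theta)\in\mathcal X$ and $f(z)-g(z)=O(z^{N+1})$ at $0$, then*
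$$|u(f,\theta)-u(g,\theta)|\le Cf'(0)^{-2-c_0/8}.$$

*Proof.* We may assume that $d=100/f'(0)$ is small. Run (2.1) successively from the four marked points, for times $\log(1/d)-6$, $2$, $2$, $2$. Let $E$ be the event of no collision, and let $(h,\theta')$ be the result on $E$. Then $h'(0)=d$, and (3.2) gives
$$u(f,\theta)-u(g,\theta)=\mathbb E\big[u(f\circ h,\theta')-u(g\circ h,\theta');\,E\big].\tag{3.3}$$

Put $\kappa=c_0/24$, $b=d^\kappa$ and $E'=E\cap\{\sup|h|>b\}$. We claim that
$$\mathbb P(E')\le C(d/b)^{2-\kappa}.\tag{3.4}$$
Perform the four explorations in lattice approximations of $(\mathbb D,\theta)$. Each divides the conformal radius by more than $4$. By Koebe's theorem, each therefore reduces the inradius. So all four interfaces come within $2e^6d$ of the origin.

Suppose the final unexplored domain reaches beyond radius $b$. It then contains a path of hexagons crossing the annulus of radii $2e^6d$ and $b$. Cut the annulus along this path, and order four crossings by the four interfaces from left to right. The left sides of all four, and the right side of the last, contain five disjoint monochromatic crossings. The last two have different colours.

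Now (A) bounds the discrete probability. The condition $\sup|h|>b$ is open under locally uniform convergence, so four applications of (B) prove (3.4).

By Koebe's estimates, $\varphi=f^{-1}\circ g$ maps $\{|w|\le1/10\}$ into $\mathbb D$. The Schwarz lemma gives $|\varphi(w)-w|\le2(10|w|)^{N+1}$. Also, when $|z|\le1-y$, the image under $h$ of the disc of radius $y/2$ about $z$ contains the disc of radius $dy^2/64$ about $h(z)$. Hence (3.1) applies to $f\circ h$ and $g\circ h$, with $\chi=h^{-1}\circ\varphi\circ h$, provided that
$$\sup_{|z|\le1-y}|h(z)|\le b\qquad\text{and}\qquad 2(10b)^{N+1}<dy^2/64.$$
The first condition always holds for $y=d^{1/4}$, because $|h(z)|\le d/(1-|z|)^2$. On $E\setminus E'$ it also holds for $y=d^{3/c_0}$. If $\kappa N>1+6/c_0$, the second condition holds for both choices when $d$ is small. Therefore (3.3) is at most
$$Cd^3+Cd^{\,c_0/4+(1-\kappa)(2-\kappa)}\le Cd^{\,2+c_0/8}$$
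in absolute value. ∎

### 3.3 Mixing of the remaining variables

Alternate the four processes (2.1) in equal time steps, and let the step size tend to zero. While the gap stays above a positive cutoff, all coefficients are smooth and bounded. The process therefore converges to the one with averaged generator:
$$d\theta_j=\sqrt{\tfrac32}\,dB_j+\frac14\sum_{k\ne j}\cot\frac{\theta_j-\theta_k}2\,dt,\qquad \partial_th_t=-\frac{zh_t'}4\sum_j\frac{e^{i\theta_j}+z}{e^{i\theta_j}-z}.\tag{3.5}$$
Since $u$ is continuous and vanishes uniformly at collisions, (3.2) holds for this process as well.

Define
$$\psi(\theta)=\prod_{j<k}\Big(\sin\frac{\theta_k-\theta_j}{2}\Big)^{1/3},\qquad \Pi(f,\theta)=f'(0)^{-5/4}\psi(\theta).$$
The identity $\cot(x-y)(\cot y-\cot x)=1+\cot x\cot y$ gives, for each $j$,
$$3\partial_j^2\psi+\sum_{k\ne j}\cot\frac{\theta_k-\theta_j}2\,\partial_k\psi=-\frac54\psi.$$
Let $\mathbb P^*$ be the law of (3.5) weighted by the martingale $e^{5t/4}\psi(\theta_t)\mathbf 1_{t<\zeta}/\psi(\theta_0)$. Under $\mathbb P^*$ there are no collisions, and
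$$d\theta_j=\sqrt{\tfrac32}\,dB_j+\frac12\sum_{k\ne j}\cot\frac{\theta_j-\theta_k}2\,dt.\tag{3.6}$$
This is circular Dyson Brownian motion, reversible for $\psi^4d\theta$; its connection with SLE is studied in [Ca, HL]. For $U=u/\Pi$, equation (3.2) becomes
$$U(f,\theta)=\mathbb E^*\,U(f\circ h_t,\theta_t).\tag{3.7}$$

Write $F_t=f\circ h_t/(f\circ h_t)'(0)=z+\sum_{n\ge2}a_n(t)z^n$, and put $Z_t=(\theta_t,a_2,\dots,a_N)$. The $a_n$ are uniformly bounded, since $F_t$ is univalent. With $a_1=1$, equation (3.5) gives
$$\dot a_n=-(n-1)a_n-\frac12\sum_{k=1}^{n-1}ka_k\sum_je^{-i(n-k)\theta_j}.\tag{3.8}$$
Thus $Z$ is a finite-dimensional diffusion.

**Lemma 5.** *Under $\mathbb P^*$, uniformly in the initial quads:*

*(i) $\mathbb E^*[1/\psi(\theta_t)]\le C$ for $t\ge1$.*

*(ii) Any two laws of $Z_T$, taken modulo $\mathcal R$, differ by at most $Ce^{-0.85T}$ in total variation.*

*Proof.* The mean $\bar\theta$ is a Brownian motion of variance $3t/8$, independent of the relative coordinates $\theta_j-\bar\theta$. Drive the relative coordinates of two copies by the same noise, and let $v$ be their difference. Since $\frac d{dx}\cot(x/2)\le-\frac12$ and $\sum_j v_j=0$,
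$$\frac d{dt}|v|^2\le-\frac12\sum_{j<k}(v_j-v_k)^2=-2|v|^2.\tag{3.9}$$

(i) We use the coupling of [ATW]. Start copies at $\theta$ and $\theta'$ with the same noise. Add to the second a drift of sufficiently large constant magnitude, directed towards the first. By (3.9), they meet by time one. Girsanov's theorem and Cauchy–Schwarz give
$$\big(\mathbb E^*_\theta\,\psi(\theta_{t=1})^{-1}\big)^2\le C\,\mathbb E^*_{\theta'}\,\psi(\theta_{t=1})^{-2}.$$
Integrating over $\theta'$ against the invariant measure bounds the right side by $C\int\psi^2$. The Markov property handles $t>1$.

(ii) Couple the relative coordinates as above. Couple the means by reflection until the time $\tau$ at which they agree modulo $2\pi/3$, and synchronously afterwards. Before $\tau$, their difference is a Brownian motion of variance $3t/2$ in an interval of length $2\pi/3$. Hence $\mathbb P(\tau>t)\le Ce^{-27t/16}$.

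By (3.9) and the triangular form of (3.8), the distance modulo $\mathcal R$ satisfies
$$\operatorname{dist}(Z_t,Z'_t)\le Ce^{-0.95(t-\tau)}.\tag{3.10}$$

To convert this into a total variation bound, take a continuous $\mathcal R$-invariant function $g$ with $|g|\le1$. Put $W(t,Z)=\mathbb E^*[g(Z_T)\mid Z_t=Z]$. This is a continuous distributional solution of
$$\Big(\partial_t+V+\tfrac34\sum_j\partial_{\theta_j}^2\Big)W=0\qquad\text{on }(-\infty,T)\times\Theta\times\mathbb C^{N-1},$$
where $V$ is the drift in (3.6) and (3.8).

This operator satisfies Hörmander's bracket condition. Modulo the fields $\partial_{\theta_j}$, the $q$-fold bracket of $\partial_{\theta_1}$ with $V$ is the following variation of $F$:
$$-\frac12\sum_{m=1}^{N-1}(-im)^qe^{-im\theta_1}\,z^{m+1}F'(z)\pmod {z^{N+1}}.$$
The polynomials $z^{m+1}F'(z)$ form a complex basis of the coefficient space. The vectors $((-im)^qe^{-im\theta_1})_m$, for $q\ge1$, span $\mathbb C^{N-1}$ over $\mathbb R$, because a real trigonometric polynomial whose derivatives all vanish at a point is constant. The field $\partial_t+V$ supplies the time direction.

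By Hörmander's theorem [Hö], all distributional solutions are smooth. The closed graph theorem then bounds their gradients on compact sets in terms of their supremum. So for each compact $\mathcal K\subset\Theta$,
$$|W(t,Z)-W(t,Z')|\le C_{\mathcal K}\operatorname{dist}(Z,Z')\tag{3.11}$$
whenever $t\le T-1$, the angles of $Z$ lie in $\mathcal K$, and its coefficients are those of a univalent map. For distant $Z'$ this just uses $|W|\le1$.

By (i), choose $\mathcal K$ so that from any starting point the angles lie in $\mathcal K$ at time one with probability at least $1-e^{-10}$. Let $\sigma$ be the first integer in $[0.9T,T-1]$ with $\theta_\sigma\in\mathcal K$. No such integer exists with probability at most $Ce^{-T}$. Optional stopping, (3.10) and (3.11) give
$$|W(0,Z_0)-W(0,Z_0')|\le Ce^{-T}+Ce^{-0.855T}\,\mathbb E e^{0.95\tau}\le Ce^{-0.85T}.\qquad∎$$

Set $\eta=\min(c_0/8,1/20)$.

**Lemma 6.** *There is $\Lambda\in\mathbb R$ such that $|u-\Lambda\Pi|\le Cf'(0)^{-2-\eta}$ on $\mathcal X$.*

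*Proof.* Let $I(\rho)$ be the smallest closed interval containing all values of $U$ on quads with $f'(0)=\rho$. By (3.7), these intervals decrease as $\rho$ increases. By Lemma 5(i), $I(100e)\subset[-C,C]$.

Start two processes with $f'(0)=e^T\rho$, where $T\ge1$, and couple them using Lemma 5(ii). When $Z_T$ and $Z'_T$ agree modulo $\mathcal R$, Lemma 4 bounds the difference of the final values of $U$ by $C\rho^{-3/4-\eta}/\psi(\theta_T)$. Hence (3.7) and Lemma 5(i) give
$$|I(e^T\rho)|\le Ce^{-0.85T}|I(\rho)|+C\rho^{-3/4-\eta}.$$
Fix $T$ with $Ce^{-0.85T}\le e^{-0.81T}$. Since $3/4+\eta\le0.8$, iteration gives $|I(\rho)|\le C\rho^{-3/4-\eta}$ for $\rho\ge100e$. Take $\Lambda$ in the intersection of the intervals and multiply by $\Pi$. For $\rho<100e$ the claim is trivial. ∎

### 3.4 Proof of Proposition 2

Assume $\|\mu\|\le1$ and $R\ge1000r$, since otherwise both bounds are trivial.

Reveal $\partial B_R$. For $r\le\rho<R$, follow every interface inward from $\partial B_R$, until it returns or is about to reveal a hexagon of $B_\rho$. Let $D_\rho$ be the unexplored component containing $B_\rho$. It is simply connected.

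The boundary colours of $D_\rho$ change exactly at the tips of the stopped interfaces. Indeed, adjacent revealed hexagons of opposite colours are joined to $\partial B_R$ by revealed paths of their own colours. These paths trap an interface away from $B_\rho$, and that interface has been explored up to the two hexagons.

Let $F$ be a function of the resulting hole of radius $R$, with $|F|\le1$. Condition on everything outside $D_\rho$. If there are at most two tips, $F$ is determined. If there are four, then $D_\rho$ is a lattice quad, and $F$ depends only on whether it is crossed. Taking $\rho=r$ and using the four-arm bound in (A) proves (a).

For (b), we first transfer Lemma 6 to the lattice. For fixed $K$ and large $r$, each $\mathcal R$-invariant $\mu$ admits $\Lambda$ such that
$$|u_\mu(Q)-\Lambda\Pi(Q/r)|\le Cf'(0)^{-2-\eta}\tag{3.12}$$
for all lattice quads $Q\subset B_{3Kr}$ with $Q/r=(f,\theta)$ and $f'(0)\ge100$.

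Otherwise, take a sequence of counterexamples with $r\to\infty$, for a constant larger than that in Lemma 6. Extract $u$ and its constant $\Lambda$, and then extract a convergent sequence of quads violating (3.12) for this $\Lambda$. This contradicts Lemma 6, or Lemma 3(i) if the limiting gap is zero.

Applying (3.12) to $\Diamond_{R'}$ gives
$$|\Lambda|\le C(R'/r)^{5/4}|u_\mu(\Diamond_{R'})|+C(r/R')^{3/4+\eta}.\tag{3.13}$$

Now explore through the radii $\rho_j=\lfloor2^{-j}R\rfloor\ge200r$, $j\ge1$. Stop at the first radius with at most four tips. By the six-arm bound, the probability of stopping at $j$ is at most $C2^{-5j/2}$, and that of never stopping is at most $C(r/R)^{5/2}$. The exploration does not depend on the hole. Therefore (3.12) gives
$$\|T_R\mu\|\le C\sum_j2^{-5j/2}\Big(|\Lambda|(r/\rho_j)^{5/4}+(r/\rho_j)^{2+\eta}\Big)+C(r/R)^{5/2}.$$
This is at most $C|\Lambda|(r/R)^{5/4}+C(r/R)^{2+\eta}$. Inserting (3.13) proves (b). ∎

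## 4. Renormalization

### 4.1 States and cells

A *field* assigns parameters $(p_x,s_x)\in[0,1]^2$ to each site. Sample $X_x=(\omega_x,A_x,Y_x)$ with all components independent, where $\omega_x$ is Bernoulli$(p_x)$ and $A_x$ is Bernoulli$(s_x)$. Call an element *active* if $A=1$ at all its sites. Use $\Phi$ on active elements and $\Phi^0$ on the others. The constant field $(\frac12,0)$ gives standard percolation, and the constant field $(p,1)$ gives $G_p$.

Let $r_k=r_0M^k$, where $M$ is a large integer and $r_0$ is a large multiple of $16L$. Let $G^k$ be the configuration obtained by using $\Phi^{r_k/16}$ in place of $\Phi$. From now on $C$ may depend on $L,M,r_0$, whereas $C_0$ denotes absolute constants. Assume $\varepsilon\le1/16$.

The *state* $S_k(x)$ consists of:

- the variables $X$ on $B_{2r_k}(x)\setminus B_{r_k/2}(x)$;
- the partition of the open sites of $B_{r_k}(x)\setminus B_{r_k-L}(x)$ by $G^k$-connectivity within $B_{r_k}(x)$.

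Since $L\le r_k/16$, it has the following replacement property.

**(R)** The state $S_k(x)$ is a function of $X$ on $B_{2r_k}(x)$. Together with $X$ outside that ball, it determines all $G^k$-connections between sites outside $B_{r_k-L}(x)$, within any region containing $B_{r_k}(x)$.

A *level-$k$ grid* is a tiling by closed lattice triangles of side $r_k/8$, called *cells*. Any lattice translate is allowed. Let $\Sigma$ be a set of parameter pairs containing $(\frac12,0)$. A field is *$k$-admissible* if it takes values in $\Sigma$ and is constant in the interior of each cell of some level-$k$ grid. It is then $j$-admissible for all $j\le k$.

Let $\delta_k(\Sigma)$ be the supremum of the norm of the difference between two laws of $S_k(z)$. The supremum is over pairs of fields, admissible for the same grid, that differ only on one cell, with $z$ a vertex of that cell.

Given a field, a site $x$ and a direction $v=(v_1,v_2)$, let $\nu_k$ be the derivative of the law of $S_k(x)$ when $(p_x,s_x)$ alone moves in direction $v$. It has mass zero. Put
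$$N_k=\|\nu_k\|,\qquad w=|v_1|+\varepsilon|v_2|.$$
Changing $A_x$ changes $G^k$ with probability at most $C\varepsilon$. Hence
$$N_k\le Cw.\tag{4.1}$$

Finally, consider the field equal to $(p,s)$ on $B_{2r_k}$ and standard elsewhere. Let $\lambda_k(p,s;v)$ be the derivative, at the site $0$ in direction $v$, of the probability that $G^k$ crosses $\Diamond_{16r_k}$. It is linear in $v$ and polynomial in $(p,s)$. By (R), $|\lambda_k|\le N_k$ for the constant field $(p,s)$.

### 4.2 One step

**Lemma 7.** *Let $M$ be large, and then let $r_0$ be large. Suppose that $\delta_k(\Sigma)\le M^{-10}$. For every $k$-admissible field and every $x$,*
$$N_{k+1}\le M^{-9/8}N_k+Cwr_k^{-3}.\tag{4.2}$$
*If the field is constant, then also*
$$N_{k+1}\le C_0M^{5/4}|\lambda_{k+2}|+C_0M^{-2-\eta}N_k+Cwr_k^{-3}.\tag{4.3}$$

*Proof.* Take $x=0$, $r=r_k$ and $R=r_{k+1}$. Conditionally on any $\omega$ and $A$, the configurations $G^k,G^{k+1},G^{k+2}$ agree on $B_{32r_{k+2}}$ except with probability $C\varepsilon r^{-3}$. We may thus compute $S_{k+1}(0)$ and $\lambda_{k+2}$ using $G^k$, at a cost of $Cwr^{-3}$.

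Reset the field to $(\frac12,0)$ on the cells meeting $B_{R/8}\setminus B_{8r}$, one cell at a time. For a vertex $z$ of such a cell, $B_{2r}(z)$ is disjoint from $B_{2r}$ and contained in $B_{R/2}$. By (R), $S_{k+1}(0)$ is a function of three independent objects: $S_k(0)$, $S_k(z)$, and $X$ outside these two balls.

One reset therefore changes the Markov kernel from $S_k(0)$ to $S_{k+1}(0)$ by at most $\delta_k$, uniformly in its input. It does not change $\nu_k$. There are at most $C_0M^2$ resets, so together they change $\nu_{k+1}$ by at most $C_0M^{-8}N_k$.

After the resets, the configuration in $B_{9r}$ defines a hole, and $B_{R/16}\setminus B_{9r}$ carries independent standard percolation. Let $\mu$ be the derivative of the law of this hole. By (R), $\|\mu\|\le N_k$. Moreover, $S_{k+1}(0)$ is a function of the hole of radius $R/16$ and the independent variables outside $B_{R/16}$. Thus
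$$N_{k+1}\le\|T_{R/16}\mu\|+C_0M^{-8}N_k+Cwr^{-3}.\tag{4.4}$$
Proposition 2(a) now proves (4.2) for large $M$.

For a constant field, use the grid with a vertex at $0$. The reset field is $\mathcal R$-invariant, and hence so is $\mu$. In the field defining $\lambda_{k+2}$, similarly reset the at most $C_0M^4$ cells meeting $B_{2r_{k+2}}\setminus B_{8r}$. This leaves the same signed hole surrounded by standard percolation. Therefore
$$|\lambda_{k+2}-u_\mu(\Diamond_{16r_{k+2}})|\le C_0M^{-6}N_k+Cwr^{-3}.$$
Combining this with (4.4) and Proposition 2(b), for $K=2M^2$, proves (4.3). ∎

Put $\gamma=2+\eta/2$. Fix $M$ so large that Lemma 7 holds and the constant in (4.3) satisfies
$$C_0\big(M^{5/4-\gamma}+M^{\gamma-2-\eta}\big)\le\tfrac12.\tag{4.5}$$
Then fix $r_0$. All constants now depend only on $L$.

### 4.3 Removing the unstable direction

**Lemma 8.** *There is $k_1$ such that the following holds for all small $\varepsilon$ and all $n>k_1$. Suppose that $\delta_k(\Sigma)\le M^{-10}$ for $k\le n$. Let $(p,s)\in\Sigma$, with $|p-\frac12|\le\sqrt\varepsilon$. Then*
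$$\alpha_n(p,s)=-\frac{\lambda_n(p,s;(0,1))}{\lambda_n(p,s;(1,0))}$$
*has nonzero denominator, and $|\alpha_n|\le C\varepsilon$. For the constant field $(p,s)$ and direction $(\alpha_n,1)$,*
$$N_k\le C\varepsilon r_k^{-\gamma}\qquad(k<n).\tag{4.6}$$

*Proof.* Let $v$ be any direction with $\lambda_n(p,s;v)=0$, and put $b_k=M^{\gamma k}N_k$. For $0\le k\le n-2$, inequality (4.3) and the bound $|\lambda_{k+2}|\le N_{k+2}$ give
$$b_{k+1}\le C_0M^{5/4-\gamma}b_{k+2}\mathbf 1_{k+2<n}+C_0M^{\gamma-2-\eta}b_k+Cw.$$
By (4.1) and (4.5), $\max_{k<n}b_k\le\frac12\max_{k<n}b_k+Cw$. Hence
$$N_k\le C(|v_1|+\varepsilon|v_2|)\,r_k^{-\gamma}\qquad(k<n).\tag{4.7}$$

For a lower bound, test $\nu_k$ against the crossing of $B_{r_k}$. In standard percolation, its derivative in direction $(1,0)$ is at least $cr_k^{-2}$, by (A). Conditionally on either value of $\omega_0$, our configuration in $B_{r_k}$ can be coupled with the standard one with error at most $Cr_k^2\sqrt\varepsilon$. Using (4.1) in direction $(0,1)$, we obtain
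$$N_k\ge|v_1|\big(cr_k^{-2}-Cr_k^2\sqrt\varepsilon\big)-C\varepsilon|v_2|.$$
Since $\gamma>2$, we can fix $k=k_1$ so large, and then take $\varepsilon$ so small, that comparison with (4.7) gives $|v_1|\le C\varepsilon|v_2|$.

In particular, $(1,0)$ is not in the kernel of $\lambda_n$. Taking $v=(\alpha_n,1)$ proves the other assertions. ∎

Fix $n>k_1$ and consider the differential equation
$$p'(s)=\alpha_n(p(s),s),\qquad p(0)=\tfrac12.\tag{4.8}$$
For a solution on $[0,t]$, put $\Sigma_t=\{(p(s),s):0\le s\le t\}$.

**Lemma 9.** *Suppose that $|p-\frac12|\le\sqrt\varepsilon$ on $[0,t]$ and that $\delta_k(\Sigma_t)\le M^{-10}$ for $k\le n$. Then*
$$|p-\tfrac12|\le C\varepsilon\ \text{ on }[0,t],\qquad\delta_k(\Sigma_t)\le C\varepsilon r_k^{-\eta/2}\quad(k\le n),\tag{4.9}$$
*with $C$ independent of $n$ and $t$.*

*Proof.* The first bound follows from Lemma 8.

For the second, take two fields as in the definition of $\delta_k$. Interpolate each $s_x$ linearly, keeping $p_x=p(s_x)$. The intermediate fields are admissible. The derivative of the law of $S_k(z)$ is a sum over the sites $x$ of the cell. The term for $x$ is a derivative in direction $(p'(s_x),1)$, multiplied by a number of absolute value at most one. For this direction $w\le C\varepsilon$. When $k=0$, the sum is at most $C\varepsilon$, by the argument for (4.1).

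Let $k\ge1$, and let $x$ be at distance $d$ from the boundary of the cell. Choose the largest $j\le k-1$ with $2r_j<d$, or take $j=0$ if there is none. Then $r_j$ is comparable to $d+1$. In the first case the field is constant on $B_{2r_j}(x)$, so (4.6) gives $N_j\le C\varepsilon r_j^{-\gamma}$. In the second case (4.1) gives the same bound. Iterating (4.2) from $j$ to $k-1$ yields
$$N_{k-1}\le C\varepsilon(d+1)^{-\gamma}\Big(\frac{d+1}{r_k}\Big)^{9/8}.$$

We have $B_{2r_{k-1}}(x)\subset B_{r_k/2}(z)$. By (R) and the truncation estimate in Lemma 7, the term for $x$ has norm at most $N_{k-1}+C\varepsilon r_k^{-3}$. There are at most $Cr_k$ sites at each distance $d$. Since $\gamma<17/8$,
$$\delta_k\le C\varepsilon r_k^{-1/8}\sum_{d=0}^{r_k}(d+1)^{9/8-\gamma}+C\varepsilon r_k^{-1}\le C\varepsilon r_k^{2-\gamma}.\qquad∎$$

Choose $\varepsilon_0$ so small that (4.9) improves both hypotheses of Lemma 9 by a factor of two. We claim that (4.8) then has a solution on $[0,1]$ satisfying (4.9).

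At $t=0$ the hypotheses hold, because $\Sigma_0$ is a single point. Whenever they hold at $t$, Lemma 8 shows that the rational function $\alpha_n$ is regular near $(p(t),t)$, so the solution extends. Each $\delta_k(\Sigma_t)$ is continuous in $t$, because $S_k$ depends on finitely many sites. The improved bounds therefore imply the hypotheses slightly beyond $t$. Finally, the solution is uniformly Lipschitz, so the hypotheses pass to increasing limits of times. This proves the claim.

Call this solution $p_n$, and let $p_*$ be a subsequential limit of $p_n(1)$. Then $|p_*-\frac12|\le C\varepsilon$. Passing to the limit at each fixed $k$ gives
$$\delta_k\big(\{(\tfrac12,0),(p_*,1)\}\big)\le C\varepsilon r_k^{-\eta/2}\qquad\text{for all }k.\tag{4.10}$$

For a site model with reflection and colour symmetry, the rhombus is crossed with probability exactly $\frac12$ whenever $p_x\equiv\frac12$ and $(s_x)$ is reflection invariant. Thus $\lambda_n(\frac12,s;(0,1))=0$. Uniqueness for (4.8) gives $p_n\equiv\frac12$, and so $p_*=\frac12$.

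## 5. Proof of Theorem 1

Put $a=\eta/8$. For large $n$, choose $k$ with $r:=r_k\le n^{1-a}<r_{k+1}$. Under the constant field $(p_*,1)$, the configurations $G_{p_*}$ and $G^k$ agree on $B_{3n}$ except with probability $Cn^2e^{-cr}$.

In lattice coordinates $(x_1,x_2)$, define three networks of lines:
$$\Gamma_i=\{x_1\equiv30ri\}\cup\{x_2\equiv30ri\}\pmod{90r},\qquad i=0,1,2.$$
Fix a level-$k$ grid. Each of its cells is within distance $5r$ of at most two networks. Assign each cell meeting $B_{3n}$ to a network at distance greater than $5r$ from it. At stage $i$, reset the field to $(\frac12,0)$ on the cells assigned to $\Gamma_i$. After three stages, the configuration in $B_{3n}$ is standard percolation.

Let $\mathcal D_i$ record the following data for the closed rhombic faces of $\Gamma_i$ that meet $B_{2n}$:

- the states of all elements having a site within distance $L$ of $\Gamma_i$;
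- which sites within distance $L$ of $\Gamma_i$ are connected inside each face.

By (R) and (4.10), one reset at stage $i$ changes the law of $\mathcal D_i$ by at most $Cr^{-\eta/2}$. So the configurations before and after stage $i$ can be coupled to have the same $\mathcal D_i$, except with probability
$$C(n/r)^2r^{-\eta/2}\le Cn^{-a}.$$

Suppose the two records agree. Split an open path in either configuration at its visits to the $L$-neighbourhood of $\Gamma_i$. Between consecutive visits, it either uses a recorded bond or stays within one face. In the second case, replace that piece by an open path of the other configuration in the same face and with the same endpoints. Discard the initial and final pieces. Provided the original path is too large to fit in one face, this gives an open path within Fréchet distance $Cr$.

For a site model, the boundary colours of a face and the open connections inside it determine, by planarity, how the interfaces pair up the colour changes on its boundary. The loops crossing $\Gamma_i$ therefore correspond one-to-one, within Fréchet distance $Cr$.

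Composing the three couplings proves the theorem. ∎
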